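\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\dist}{{\rm d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Resonances of generic and arithmetic surfaces]{On the essential spectral gap of generic and arithmetic convex co-compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The essential spectral gap $G$ of a convex co-compact hyperbolic surface is conjectured to be $\delta/2$, where $\delta$ is the dimension of the limit set. We prove that $G\geq(1-\eps)\delta/2$ for Baire generic surfaces of large Euler characteristic whose systole is not exponentially small. In particular $G$ can be arbitrarily close to $1/2$. We also improve the bound $G\geq\delta/2-1/4$ for every convex co-compact subgroup of the modular group with $\delta>1/2$.
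\end{abstract}
\maketitle

\section{Introduction}
\noindent
Let $X=\Lambda\backslash\H$ be a non-elementary convex co-compact hyperbolic surface. It consists of a compact Nielsen region with geodesic boundary and finitely many funnels. We write $\delta\in(0,1)$ for the dimension of the limit set, and $\sys(X)$ for the length of the shortest closed geodesic. The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically from $\{\Re(s)>1/2\}$ to the plane, and its poles form the set $\mathcal R_X$ of resonances; see \cite{Bo} for background. The decay of high frequency waves is governed by the essential spectral gap
$$G(X):=\inf\left\{\sigma\ :\ \mathcal R_X\cap\{\Re(s)\geq\sigma\}\ \text{is finite}\right\}.$$

\begin{conj}[Jakobson--Naud \cite{JN}]\label{conj}
One has $G(X)=\delta/2$.
\end{conj}

Upper bounds have been much studied. Naud \cite{Na} proved that $G(X)<\delta$, and Bourgain and Dyatlov \cite{BD} that $G(X)<1/2$. Recent quantitative results are in \cite{CD,So}. In the other direction, Guillarmou and Naud \cite{GN} obtained $G(X)\geq-\delta^2$, and the main theorem of \cite{JN} gives
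\begin{equation}\label{old}
G(X)\geq\frac\delta2-\delta^2\quad\text{in general},\qquad G(X)\geq\frac\delta2-\frac14\quad\text{in the arithmetic case}.
\end{equation}
Here the arithmetic case means that $\delta>1/2$ and that $\Lambda$ lies in an arithmetic group. To our knowledge neither bound has been improved; see the accounts in \cite{JNS,GJ}. The first never exceeds $1/16$ and is negative for $\delta>1/2$. The second stays below $1/4$.

\bigskip
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary and $\chi(\Sigma)<0$. Let $\T(\Sigma)$ be the Teichm\"uller space of convex co-compact structures on its interior, the boundary lengths being free. We call $X$ {\it generic} if it lies in a certain dense $G_\delta$ subset of $\T(\Sigma)$, which is defined in \S\ref{baire} and depends only on $\Sigma$. Our main result is the conjectured lower bound, up to a factor which tends to $1$ as the topology grows.

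\begin{thm}\label{main}
For every $\eps>0$ there exists $C_\eps>0$ with the following property. If $|\chi(\Sigma)|\geq C_\eps$, then every generic $X\in\T(\Sigma)$ with $\sys(X)\geq e^{-|\chi(\Sigma)|/C_\eps}$ satisfies
$$G(X)\geq(1-\eps)\frac\delta2.$$
\end{thm}

The conditions on $\chi$ and on the systole hold near any cover of large degree of a given surface. Such covers have the same $\delta$, and $\delta$ is continuous on $\T(\Sigma)$. Starting from surfaces with $\delta$ close to $1$, we obtain
$$\sup_X G(X)=\frac12.$$
So the gap of \cite{BD} cannot be made uniform in $X$.

Theorem \ref{main} comes from an explicit bound valid for every topological type. Cut $\Sigma$ along finitely many disjoint simple arcs with endpoints on $\partial\Sigma$. We call a component $Y$ of the result a {\it piece}, and $\chi(Y)-\chi(\Sigma)$ its {\it corank}. Let $\delta_Y$ be the critical exponent of the subgroup $\pi_1(Y)\subset\Lambda$.

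\begin{thm}\label{pieces}
Let $X\in\T(\Sigma)$ be generic. Then $G(X)\geq0$, and for every piece $Y$ of corank $d\geq1$,
$$G(X)\geq\frac{\delta_Y}2-\frac{2\delta}{d}.$$
\end{thm}

For subgroups of the modular group we improve (\ref{old}) with no genericity assumption.

\begin{thm}\label{arith}
Let $\Lambda\subset{\rm PSL}_2(\Z)$ be torsion free and convex co-compact, with $\delta>1/2$. There exists $\kappa_0>0$ such that
$$G(X)\geq(1+\kappa_0)\left(\frac\delta2-\frac14\right).$$
If $\delta>5/6$ one can take $\kappa_0=2\delta-5/3$, that is, $G(X)\geq(\delta-\frac12)(\delta-\frac13)$.
\end{thm}

\noindent The last bound tends to $1/3$ as $\delta\to1$, instead of $1/4$.

These results carry over to the hyperbolic lattice point problem. The argument of \cite[\S4]{JN} uses only the existence of infinitely many resonances in a half-plane. For $0<\rho<G(X)$ and almost all $(z,z')$, it shows that $\#\{\gamma\in\Lambda:\dist(z,\gamma z')\leq T\}$ differs from every exponential polynomial in $T$ by $\Omega(e^{\rho T})$.

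We do not prove that $G(X)\geq\delta/2$ for all $X$. Theorem \ref{main} has a loss for each fixed topological type. It concerns Baire category, not measure, and it says nothing about a prescribed surface. The upper bound in Conjecture \ref{conj} is not addressed.

\bigskip
The plan of the paper is as follows. In \S2 we recall the trace formula of \cite{JN} and study how lengths vary with the generators of $\Lambda$. We use there the strip deformations of Thurston \cite{Th}; see also \cite{DGK}. Theorems \ref{main} and \ref{pieces} are proved in \S3. At frequency $t$, the trace formula loses a factor $t^\delta$. The mean square over frequencies in \cite{JN} separates geodesics of length up to $\delta^{-1}\log t$, so this factor costs $\delta^2$. We average instead over $d$ of the generators. This separates many geodesics of length $\frac d2\log t$, and the cost becomes $2\delta/d$. In \S4 we prove Theorem \ref{arith}, by showing that the bias of traces in residue classes forces irregularities in short intervals. This is in the spirit of Granville and Soundararajan \cite{GS}.

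\section{The trace formula and deformations of Schottky groups}

\subsection{The approximate trace formula}
Let $\mathcal P$ be the set of oriented primitive closed geodesics of $X$. For $\phi\in C_0^\infty(\R)$ put
$$\mathcal S_X(\phi):=\sum_{k\geq1}\sum_{\gamma\in\mathcal P}\frac{l(\gamma)}{1-e^{-kl(\gamma)}}\phi(kl(\gamma)),\qquad \widetilde\phi(s):=\int e^{su}\phi(u)\,du.$$
The following is \cite[Proposition 3.1]{JN}. It rests on the fractal bound of \cite{GLZ} for Selberg's zeta function.

\begin{propo}\label{trace}
Let $\rho>G(X)$. There exist $\rho_0\leq\rho$, a finite family $\mathcal F$ of points of $\{\Re(s)\leq\delta\}$, and $C>0$ such that for all $\phi\in C_0^\infty(\R)$,
$$\Big|\mathcal S_X(\phi)-\sum_{\lambda\in\mathcal F}\widetilde\phi(\lambda)\Big|\leq C\int(1+|y|)^\delta|\widetilde\phi(\rho_0+iy)|\,dy.$$
\end{propo}

Fix $\varphi\in C_0^\infty(-3,3)$ with $\varphi\geq0$ and $\varphi=1$ on $[-2,2]$. Let $S_X(t,T):=\mathcal S_X(\phi)$ for $\phi(u)=e^{itu}\varphi(u-T)$. For this function, $\widetilde\phi(s)=O(e^{T\Re(s)}(1+|t+\Im(s)|)^{-N})$ in vertical strips, for every $N$. Hence if $\rho>G(X)$, $\delta'\geq\delta$ and $N\geq1$, there is $m$ such that
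\begin{equation}\label{upper}
|S_X(t,T)|\leq m\left(t^{\delta'}e^{\rho T}+t^{-N}e^{T}\right)\qquad\text{for all }t,T\geq1.
\end{equation}

\subsection{Schottky generators}
Put $r=1-\chi(\Sigma)$ and choose $r$ disjoint arcs which cut $\Sigma$ into a disc. Realize them in $X$ as complete geodesics orthogonal to the boundary of the Nielsen region. This gives half-planes $D_a$ with disjoint closures, indexed by the letters $a\in\{1,\dots,r,\bar1,\dots,\bar r\}$. It also gives free generators $g_a\in{\rm SL}_2(\R)$ of a lift of $\Lambda$, with $g_{\bar a}=g_a^{-1}$, such that
\begin{equation}\label{pingpong}
g_a(\H\setminus D_{\bar a})\subset D_a.
\end{equation}
Let $I_a\subset\partial\H$ be the closed interval bounding $D_a$. For a word $w=a_1\cdots a_n$ put $g_w=g_{a_1}\cdots g_{a_n}$. Oriented closed geodesics correspond to cyclically reduced words, up to rotation. For such a word, let $\ell_w$ be the length of the geodesic, and $w^+,w^-$ the attracting and repelling fixed points of $g_w$. We use the following standard facts \cite[Chapters 14, 15]{Bo}. The constants in the first two are uniform over compact families of Schottky generators.
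\begin{enumerate}
\item[(S1)] If $ww'$ is reduced, then $\|g_{ww'}\|\asymp\|g_w\|\,\|g_{w'}\|$.
\item[(S2)] If $w$ is cyclically reduced with $n\geq1$ letters, then $\ell_w\asymp n$ and $2\cosh(\ell_w/2)=|\tr g_w|\asymp\|g_w\|$.
\item[(S3)] For $a_1\cdots a_m$ reduced, $w^+\in g_{a_1\cdots a_{m-1}}(I_{a_m})$ if and only if $www\cdots$ begins with $a_1\cdots a_m$.
\item[(S4)] A non-elementary convex co-compact group of exponent $\delta$ has $\asymp e^{\delta L}$ elements with $\|g\|^2\leq e^L$.
\end{enumerate}

If $Y$ is a piece of corank $d$, the arcs can be chosen so that $\pi_1(Y)=\langle g_{d+1},\dots,g_r\rangle$. Indeed, complete the arcs defining $Y$ to a system which cuts $\Sigma$ into discs. In the dual graph, $Y$ corresponds to a connected subgraph. Extend a maximal tree of this subgraph to a maximal tree of the whole graph, and keep the arcs dual to the remaining edges.

\subsection{Gradients of lengths}
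Fix $1\leq d<r$. The letters $j,\bar j$ with $j\leq d$ are called {\it marked}, and $k_j(w)$ is the number of occurrences of $j$ and $\bar j$ in $w$. On $\mathfrak g=\mathfrak{sl}_2(\R)$ we use the non-degenerate form $\langle\xi,\xi'\rangle=\frac12\tr(\xi\xi')$ and some Euclidean norm $|\cdot|$. For distinct $x,y\in\partial\H$ let
$$\xi(x,y)=\frac1{x-y}\begin{pmatrix}x+y&-2xy\\2&-x-y\end{pmatrix}$$
be the matrix with eigenvalue $1$ on the line $x$ and $-1$ on the line $y$. The map $\xi$ is a diffeomorphism onto the hyperboloid $\langle\xi,\xi\rangle=1$. Moreover $\langle\xi(x,y),\xi(x,y')\rangle=1$ for all $y,y'\neq x$.

For $j\leq d$, choose a geodesic orthogonal to $\partial D_j$, with endpoints $x_j\in I_j$ and $y_j$, and put $H_j=\xi(x_j,y_j)$. For $u\geq0$ and small $\eta\in\mathfrak g^d$, replace $g_j$ by
$$e^{\eta_j}e^{uH_j}g_j\qquad(1\leq j\leq d),$$
and keep the other generators. Since $e^{uH_j}D_j\subset D_j$, condition (\ref{pingpong}) persists for $\eta=0$. We therefore get a continuous family of surfaces $X(u,\eta)\in\T(\Sigma)$, with lengths $\ell_w(u,\eta)$. For $w$ cyclically reduced, set
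$$v_j(w,u):=\sum_h\xi(h^+,h^-),\qquad v=(v_1,\dots,v_d).$$
Here $h$ runs over the $k_j(w)$ rotations of $w$ or $w^{-1}$ which begin with the letter $j$, and the fixed points are taken at the parameter $(u,0)$.

\begin{lem}\label{grad}
There exist $c,C,u_*>0$ such that the following holds for all cyclically reduced $w$ and all $u\in[0,u_*]$.
\begin{enumerate}
\item The differential of $\eta\mapsto\ell_w(u,\eta)$ at $0$ is $2\sum_j\langle\eta_j,v_j(w,u)\rangle$.
\item $\langle H_j,v_j\rangle\geq ck_j(w)$ and $|v_j|\leq Ck_j(w)$. In particular $\ell_w(u,0)$ is non-decreasing in $u$.
\item If $k_j(w)=1$, then $\langle v_j,v_j\rangle=1$. If $k_j(w)\geq2$, then $\langle v_j,v_j\rangle\geq2$ at $u=u_*$.
\item If $w$ has $n$ letters, then $|\partial_\eta^\alpha\ell_w(u,\eta)|\leq C_\alpha n^{|\alpha|}$ for $|\alpha|\geq1$ and $\eta$ small.
\end{enumerate}
\end{lem}
\noindent{\it Proof}. We have $g_h=\pm(\cosh(\ell_h/2)+\sinh(\ell_h/2)\xi(h^+,h^-))$. Taking traces, we see that multiplying $g_h$ on the left by $e^{\eta_j}$ changes its length by $2\langle\eta_j,\xi(h^+,h^-)\rangle$ to first order. An occurrence of $\bar j$ in $w$ is an occurrence of $j$ in $w^{-1}$, which has the same length. Summing over occurrences gives (1).

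For all $u\geq0$ and all $h$ beginning with $j$, the point $h^+$ lies in a fixed compact subset $K_j$ of the interior of $I_j$, and $h^-$ lies in $\bigcup_{a\neq j}I_a$. Take coordinates in which $I_j=[0,\infty]$, $x_j=1$ and $y_j=-1$. Then
$$\langle H_j,\xi(x,y)\rangle=\frac{1-xy}{x-y}>0\qquad\text{for }y<0<x,$$
and (2) follows by compactness.

As $u\to\infty$, the points $h^+$ tend uniformly to $x_j$. So the pairwise products of the terms of $v_j$ tend uniformly to $1$. Choose $u_*$ so that they are non-negative. Then $\langle v_j,v_j\rangle\geq k_j(w)$ at $u_*$, which gives (3).

Finally, $\partial^\alpha_\eta\tr g_w$ is a sum of $O(n^{|\alpha|})$ traces of products in which at most $|\alpha|$ letters are replaced by bounded matrices. By (S1) and (S2), each of these is $O(|\tr g_w|)$. Since $|\tr g_w|\geq2+c$, we get (4). $\square$

\bigskip
Thus a single occurrence of $j$ puts $v_j$ on the hyperboloid. With several occurrences, $v_j$ is rarely close to it.

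\begin{lem}\label{remez}
For every $k$ there is $C_k$ with the following property. If $w$ has at most $k$ marked letters and $k_j(w)\geq2$, then for all $\beta>0$,
$${\rm meas}\{u\in[0,u_*]\ :\ |\langle v_j,v_j\rangle-1|\leq\beta\}\leq C_k\beta^{1/(4k)}.$$
\end{lem}
\noindent{\it Proof}. At $\eta=0$, the trace $\tr g_w$ and its first derivatives in $\eta$ are Laurent polynomials in $e^u$ of degree at most $k$. By Lemma \ref{grad}(1), so are the entries of $\sinh(\ell_w/2)v_j$. Hence
$$P(u):=\sinh^2(\ell_w/2)\left(\langle v_j,v_j\rangle-1\right)$$
is a Laurent polynomial in $e^u$ of degree at most $2k$. By Lemma \ref{grad}(2) and (3), we have $P(u_*)\geq\sinh^2(\ell_w(u,0)/2)$ for all $u\leq u_*$. So $|P(u)|\leq\beta P(u_*)$ on the set in question. Now apply Remez's inequality: a non-zero polynomial $p$ of degree at most $n$ on an interval $J$ satisfies ${\rm meas}\{|p|\leq\beta\sup_J|p|\}\leq4|J|\beta^{1/n}$. $\square$

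\section{Proof of the main result}
The key estimate is the following.

\begin{propo}\label{large}
Let $X_0\in\T(\Sigma)$, and let $Y$ be a piece of corank $d\geq1$ with $\delta_Y=\delta_Y(X_0)>0$. Let $U$ be a neighborhood of $X_0$ and let $\eps>0$. There are $c,C>0$ such that, for all large $L$, one can find $X\in U$ and $1\leq T\leq dL+C$ with
$$|S_X(e^{(2+2\eps)L},T)|^2\geq cL^{-1}e^{\delta_YdL}.$$
\end{propo}

We prove it in \S\ref{isol} and \S\ref{msq}. We use the family $X(u,\eta)$ through $X_0$, with generators adapted to $Y$. Constants do not depend on $L$.

\subsection{Isolated geodesics}\label{isol}
Let $W_L$ be the set of words
$$w=1\,w_1\,2\,w_2\cdots d\,w_d,$$
where each $w_j$ is a reduced word in the unmarked letters with $\|g_{w_j}\|^2\leq e^L$. These words are cyclically reduced and primitive. No one of them is a rotation of another, or of the inverse of a word of $W_L$. By (S4) we have $\#W_L\asymp e^{\delta_YdL}$. Put $\beta=c_0e^{-L}$, where $c_0$ is a small constant.

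\begin{lem}\label{decode}
Let $u\in[0,u_*]$ and $w\in W_L$. Let $w'$ be cyclically reduced, with $k_j(w')=1$ for all $j\leq d$. If $|v(w,u)-v(w',u)|\leq2\beta$, then $w'$ is a rotation of $w$ or of $w^{-1}$.
\end{lem}
\noindent{\it Proof}. After inverting $w'$ if necessary, it contains the letter $1$. We read marked indices modulo $d$. Suppose that $w'$ contains the letter $j$, and let $h,h'$ be the rotations of $w,w'$ beginning with $j$. The inverse of $\xi$ is Lipschitz on compact sets, so $h^+$ and $h'^+$ are $O(\beta)$-close on the circle $\partial\H$.

Let $g=g_{jw_j}$, taken at the parameter $(u,0)$. Then $g^{-1}h^+\in K_{j+1}$, and the Lipschitz constant of $g^{-1}$ on the circle is $O(\|g\|^2)=O(e^L)$. If $c_0$ is small enough, it follows that $g^{-1}h'^+\in I_{j+1}$. By (S3), in the cyclic word $w'$ the letter $j$ is followed by $w_j$ and then by $j+1$. Applying this for $j=1,\dots,d$ proves the lemma. $\square$

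\bigskip
Choose $u_0\leq u_*$ so small that $X(u,\eta)\in U$ for $u\leq u_0$ and $|\eta|\leq u_0$. We also require that $|\ell_w(u,0)-\ell_w(0,0)|\leq1/2$ for $w\in W_L$ and $u\leq u_0$. By Lemma \ref{grad}, this is possible with $u_0$ independent of $L$.

Words of $W_L$ have length at most $dL+O(1)$. So there are $T\in[1,dL+C]$ and $W'\subset W_L$ such that
\begin{equation}\label{many}
\#W'\geq cL^{-1}e^{\delta_YdL},\qquad|\ell_w(0,0)-T|\leq1\quad(w\in W').
\end{equation}
Let $\W$ be the set of all cyclically reduced words $w'$, up to rotation, with $\ell_{w'}(0,0)\leq T+4$. These have $O(L)$ letters, and $\#\W\leq e^{CL}$. We say that $w\in W'$ is {\it isolated at $u$} if
$$|v(w',u)-v(w,u)|>\beta\qquad\text{for all }w'\in\W\setminus\{w,w^{-1}\}.$$

\begin{lem}\label{isolated}
For $L$ large, there is $u\in[0,u_0]$ at which at least half of the words of $W'$ are isolated.
\end{lem}
\noindent{\it Proof}. Suppose that $w'$ prevents $w$ from being isolated at $u$. Each $v_j(w,u)$ lies in a fixed compact part of the hyperboloid. So by Lemma \ref{grad}(2), $k_j(w')\geq1$ for all $j$, and $w'$ has at most $k$ marked letters, where $k$ is a constant. By Lemma \ref{decode} there is $j$ with $k_j(w')\geq2$. For this $j$,
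\begin{equation}\label{near}
|\langle v_j(w',u),v_j(w',u)\rangle-1|\leq C\beta.
\end{equation}
A given $w'$ can affect only one $w\in W'$. Indeed, two words of $W_L$ whose vectors $v$ are $2\beta$-close are equal, again by Lemma \ref{decode}.

A word of $\W$ with between $1$ and $k$ marked letters has at most $k$ unmarked blocks. By (S1), (S2) and (S4), there are $O(L^ke^{\delta_YT})$ such words. Apply Lemma \ref{remez} to (\ref{near}). The average over $u\in[0,u_0]$ of the number of non-isolated words is then
$$O\left(\beta^{1/(4k)}L^ke^{\delta_YdL}\right),$$
which is $o(\#W')$ by (\ref{many}). $\square$

\subsection{A mean square over deformations}\label{msq}
Fix $u$ as in Lemma \ref{isolated}, and let $W''$ be the set of isolated words. Put
$$t=e^{(2+2\eps)L},\qquad\sigma=\beta e^{-\eps L},\qquad\eta=\sigma\zeta,$$
where $\zeta$ ranges over the unit ball of $\mathfrak g^d$. Let $\omega(\zeta)$ be a smooth probability density supported in this ball. By Lemma \ref{grad}(2) and (4), a word outside $\W$ has length greater than $T+3$ on $X(u,\sigma\zeta)$. Therefore
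$$S(\zeta):=S_{X(u,\sigma\zeta)}(t,T)=\sum_{w'\in\W}a_{w'}(\zeta)e^{it\ell_{w'}(u,\sigma\zeta)}.$$
The amplitudes $a_{w'}$ are non-negative, and they are $O(L)$ together with all their derivatives. For $w\in W''$ we have $a_w=a_{w^{-1}}\geq1$. Let $S^\flat$ be the same sum restricted to $W''$.

Take $w\in W''$ and $w'\in\W\setminus\{w,w^{-1}\}$, and put $b=|v(w',u)-v(w,u)|>\beta$. Consider the phase
$$\Phi(\zeta)=\frac{\ell_{w'}(u,\sigma\zeta)-\ell_w(u,\sigma\zeta)}{\sigma b}.$$
By Lemma \ref{grad}(1), $|\nabla\Phi(0)|\asymp1$. By Lemma \ref{grad}(4), its derivatives of order $n\geq2$ are $O(L^n\sigma^{n-1}/\beta)=o(1)$. So $\Phi$ has no critical point in the ball, uniformly in $w$ and $w'$. Since $t\sigma b\geq c_0^2e^{\eps L}$, integration by parts gives
$$\int a_wa_{w'}e^{it\sigma b\Phi}\,\omega\,d\zeta=O(e^{-ML})\qquad\text{for every }M.$$
There are at most $e^{2CL}$ such pairs. Setting $A=\sum_{w\in W''}\int a_w^2\,\omega\,d\zeta\geq\#W''$, we obtain
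$$\int S\,\overline{S^\flat}\,\omega\,d\zeta=2A+O(1),\qquad\int|S^\flat|^2\,\omega\,d\zeta=A+O(1).$$
By the Cauchy--Schwarz inequality, $\int|S|^2\omega\,d\zeta\geq A$ for large $L$. Together with (\ref{many}), this proves Proposition \ref{large}. $\square$

\subsection{Proof of Theorem \ref{pieces}}\label{baire}
For rational $\rho$, rational $\delta'\in(0,1]$ and positive integers $N,m$, let $E(\rho,\delta',N,m)$ be the set of $X\in\T(\Sigma)$ satisfying (\ref{upper}). Since $S_X(t,T)$ is continuous in $X$, this set is closed. Its boundary is therefore closed and nowhere dense. We call a surface {\it generic} if it lies on none of these countably many boundaries. By Baire's theorem, generic surfaces form a dense $G_\delta$ set.

Let $X_0$ be generic. Take rational $\rho>G(X_0)$, rational $\delta'\in[\delta(X_0),1]$, and any $N$. Then $X_0$ lies in some $E(\rho,\delta',N,m)$, hence in its interior. So (\ref{upper}) holds with the same $m$ on a neighborhood $U$ of $X_0$.

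We first show that $\rho\geq0$. Suppose not, and take $0<\eps<-\rho$ and $N>1/\eps$. Mark all generators except $g_r$. Let $T$ be a large multiple of $\ell_r$, and choose $t\in(2\pi/\ell_r)\Z$ with $t\asymp e^{\eps T}$. Integrate $S_{X(0,\sigma\zeta)}(t,T)$ against $\omega(\zeta)$, with $\sigma=t^{-1/2}$. The powers of $g_r^{\pm1}$ contribute non-negative terms, one of which is at least $\ell_r$. Every other word has $|v|\geq c$ by Lemma \ref{grad}(2). As in \S\ref{msq}, these words contribute $o(1)$ in total. But the right side of (\ref{upper}) tends to $0$, a contradiction. Hence $G(X_0)\geq0$, which also settles the pieces with $\delta_Y=0$.

If $\delta_Y>0$, take $N=d$ and combine (\ref{upper}) with Proposition \ref{large}. Since $\rho\geq0$, we get
$$L^{-1/2}e^{\delta_YdL/2}=O\left(e^{((2+2\eps)\delta'+\rho d)L}\right)\qquad(L\to\infty).$$
Thus $\rho\geq\delta_Y/2-(2+2\eps)\delta'/d$. Letting $\eps\to0$, $\delta'\to\delta$ and $\rho\to G(X_0)$ completes the proof. $\square$

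\subsection{Pieces of large dimension}
It remains to find pieces of large corank with $\delta_Y$ close to $\delta$. We need an orbit count with a constant independent of the topology.

\begin{lem}\label{orbit}
Let $0<\ell_0\leq1$ and $0<s\leq1$. Let $\Gamma$ be a torsion free convex co-compact Fuchsian group, possibly elementary, with exponent less than $s$ and no closed geodesic shorter than $\ell_0$. Then, with an absolute constant $C$,
$$n(L):=\sup_{z,z'\in\H}\#\{g\in\Gamma:\dist(z,gz')\leq L\}\leq(C/s)^{2/s}\ell_0^{-2}e^{sL}\qquad(L\geq0).$$
\end{lem}
\noindent{\it Proof}. We may assume that $\Gamma$ is non-trivial. Orbits are $\ell_0$-separated, so $n(L)\leq C\ell_0^{-2}e^L$. The projection onto the convex hull of the limit set is equivariant and does not increase distances, and the action on the hull is co-compact. Hence $M:=\sup_Ln(L)e^{-sL}$ is finite.

Suppose that $\dist(z,g_1z')\leq L$ and $\dist(z,g_2z')\leq L$, and put $h=g_1g_2^{-1}$. Then $g_1z'$ is within $L$ of both $z$ and $hz$. Let $j\geq0$ be the integer with $2L-2j-2<\dist(z,hz)\leq2L-2j$, and let $o$ be the midpoint of $[z,hz]$. The formula for the median of a hyperbolic triangle gives
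$$\cosh\dist(o,g_1z')\leq\frac{\cosh L}{\cosh(\dist(z,hz)/2)}\leq e^{j+1}.$$
So, given $h$, there are at most $n(j+2)$ choices for $g_1$. It follows that
$$n(L)^2\leq\sum_{0\leq j\leq L}n(2L-2j)\,n(j+2),\qquad\text{hence}\qquad M\leq\sum_{j\geq0}e^{-2sj}n(j+2).$$
Now $n(j+2)\leq(C\ell_0^{-2}e^{j+2})^{s/2}(Me^{s(j+2)})^{1-s/2}$. Inserting this gives $M\leq(C'/s)\ell_0^{-s}M^{1-s/2}$, which is the claim. $\square$

\begin{propo}\label{cut}
For every $\eps\in(0,1)$ there is $B>0$ with the following property. If $|\chi(\Sigma)|\geq B$ and $X\in\T(\Sigma)$ has $\sys(X)\geq e^{-|\chi(\Sigma)|/B}$, then there is a piece $Y$ of corank at least $1$ with $\delta_Y\geq\delta-\eps$.
\end{propo}
\noindent{\it Proof}. Let $N$ be the Nielsen region, of area $A=2\pi|\chi(\Sigma)|$. Let $N_1$ be the set of its points within distance $1$ of $\partial N$. We will cut along one essential simple arc, so each resulting piece has corank at least $1$. Fix $\theta>0$, small in terms of $\eps$.

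\medskip\noindent{\it Case 1: ${\rm Area}(N_1)\leq\theta A$.} Let $\alpha$ be the shortest essential arc from $\partial N$ to $\partial N$. It is simple, and the collar of $\partial N$ of width $l(\alpha)/2$ is embedded. Hence $\sys(X)\sinh(l(\alpha)/2)\leq A$, and so $1+l(\alpha)\leq\theta A$ if $B$ is large. On $N$ let $f=\min(1,\dist(\cdot,\partial N\cup\alpha))$. This function equals $1$ outside a set of area $O(\theta A)$, so its Rayleigh quotient is $O(\theta)$. The same holds for its restriction to some component $Y$ of $N\setminus\alpha$.

This component embeds isometrically in $\pi_1(Y)\backslash\H$, so the bottom of the spectrum of that surface is $O(\theta)$. By Patterson's theorem, $\delta_Y>1/2$ and $\delta_Y(1-\delta_Y)=O(\theta)$. Thus $\delta_Y\geq1-\eps$ if $\theta$ is small.

\medskip\noindent{\it Case 2: ${\rm Area}(N_1)>\theta A$.} We first find many short arcs. For $p\in\partial N$, let $\varrho(p)$ be the largest length for which the inward normal at $p$ is a shortest path to $\partial N$. Then
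$$A=\int\sinh\varrho(p)\,dp,\qquad{\rm Area}(N_1)=\int\sinh\min(1,\varrho(p))\,dp.$$
Choose $D=D(\theta)$ so large that the points with $\varrho(p)\geq D$ contribute at most $\theta A/2$ to the second integral.

If $\varrho(p)<D$, the endpoint of the normal is joined to $\partial N$ by a second shortest path. The two paths form an essential simple arc. It is homotopic to a simple geodesic arc orthogonal to $\partial N$, of length $b<2D$. In the universal cover, let $y$ be the signed distance from $p$ to the foot of this arc. Then $\tanh\varrho(p)=\tanh(b/2)\cosh y$. Since $\sinh\min(1,\varrho)\leq\cosh(1)\tanh\varrho$, each of the two feet of a given arc accounts for at most $2\cosh(1)$ in the second integral. So the number $m$ of simple orthogonal arcs of length less than $2D$ is at least $\theta A/14$.

A lift of such an arc which meets a unit ball joins two boundary lines meeting the concentric ball of radius $2D+1$. These lines bound disjoint half-planes, so their number is bounded in terms of $D$. Therefore a closed geodesic of length at most $T$, with $T\geq1$, crosses the $m$ arcs at most $C_DT$ times in all. It crosses one of them at most $\kappa T$ times, where $\kappa=C_D/m$. By the prime geodesic theorem there are then an arc $\alpha$ and a sequence $T\to\infty$ with the following property: at least $e^{(\delta-o(1))T}$ closed geodesics of length at most $T$ cross $\alpha$ at most $\kappa T$ times.

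We now bound the number of these geodesics from above. Let $\delta_*$ be the largest exponent $\delta_Y$ of a component $Y$ of $N\setminus\alpha$. We may assume that $s:=\delta_*+\eps/2\leq1$. Apply Lemma \ref{orbit} with exponent $s-\eps/4$ and $\ell_0=e^{-|\chi(\Sigma)|/B}$. For each component $Y$ and all $z,z'$, we get
$$\sum_{g\in\pi_1(Y)}e^{-s\,\dist(z,gz')}\leq M,\qquad\log M=O_\eps(1)+2|\chi(\Sigma)|/B.$$
A closed geodesic with $k\geq1$ crossings splits into $k$ segments, each lying in one component. Slide their endpoints to the midpoint of $\alpha$; this adds at most $2Dk$ to the total length. The geodesic is determined by the homotopy classes of the resulting paths, together with the sides of $\alpha$ on which they start and end. So there are at most $e^{s(T+2Dk)}(4M)^k$ such geodesics of length at most $T$. Those with $k=0$ number $O(e^{sT})$. Comparing the two counts gives
$$\delta\leq s+\kappa(2D+\log4M).$$
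Since $\kappa=O_\eps(1/|\chi(\Sigma)|)$, the last term is $O_\eps(1/B)$. It is at most $\eps/2$ when $B$ is large. $\square$

\subsection{Proof of Theorem \ref{main}}
We may assume that $\eps<1$. If $\delta\leq\eps/2$, the first bound in (\ref{old}) suffices. Otherwise put $d=\lceil8/\eps\rceil$. Let $B$ be given by Proposition \ref{cut} for the error $\eps^2/(4d)$, and take $C_\eps=2\max(B,d)$.

A piece of a piece is again a piece of $\Sigma$, since the endpoints of the new arcs can be slid off the old cuts. A piece $Y$ of corank less than $d$ has $|\chi(Y)|\geq|\chi(\Sigma)|/2$. The systole of $\pi_1(Y)\backslash\H$ is at least $\sys(X)$, so Proposition \ref{cut} applies to this surface. After at most $d$ steps we reach a piece $Y$ of corank at least $d$ with
$$\delta_Y\geq\delta-\eps^2/4\geq\delta-\eps\delta/2.$$
Theorem \ref{pieces} then gives $G(X)\geq\delta/2-\eps\delta/4-\eps\delta/4$. $\square$

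\section{Subgroups of the modular group}
In this section $\Lambda$ is as in Theorem \ref{arith}. Being free, it lifts to ${\rm SL}_2(\Z)$. The modulus $q$ is always a large prime or a product of two distinct large primes. By strong approximation, $\Lambda$ maps onto ${\bf G}_q={\rm SL}_2(\Z/q\Z)$; let $\Lambda(q)$ be the kernel. We write $x=e^{T/2}$ and $e(y)=e^{2\pi iy}$.

\subsection{Equidistribution modulo $q$}
Let $\tau$ be an irreducible representation of ${\bf G}_q$, of dimension $d_\tau$ and character $\chi_\tau$. Put
$$\Psi_\tau:=\sum_{k\geq1}\sum_{\gamma\in\mathcal P}\frac{l(\gamma)\chi_\tau(\gamma^k)}{1-e^{-kl(\gamma)}}\varphi(kl(\gamma)-T)=\frac1{2\pi i}\int_{\Re(s)=2}\frac{L'}{L}(s,\tau)\,\widetilde\varphi(s)\,x^{2s}\,ds,$$
where $L(s,\tau)$ is the twisted Selberg zeta function. By \cite[Theorem 1.1]{JNS}, this function is entire and satisfies
$$\log|L(s,\tau)|\leq Cd_\tau\log(1+d_\tau)(1+|s|^2),$$
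with $C$ depending only on $\Lambda$. Moreover $\prod_\tau L(s,\tau)^{d_\tau}$ is the Selberg zeta function of $\Lambda(q)$. So the zeros of $L(s,\tau)$ in $\{\Re(s)>1/2\}$ come from $L^2$ eigenvalues and are real. Let $\mathcal Z_\tau\subset(1/2,\delta]$ be the family of these zeros, with multiplicity. For every $\eps>0$ we have
\begin{equation}\label{explicit}
\#\mathcal Z_\tau=O(d_\tau^{1+\eps}),\qquad\Psi_\tau=\sum_{s\in\mathcal Z_\tau}\widetilde\varphi(s)x^{2s}+O(d_\tau^{1+\eps}x^{1+\eps}).
\end{equation}
Indeed, $|\log L|=O(d_\tau)$ on $\Re(s)=2$. Apply Jensen's formula and the Borel--Carath\'eodory inequality in discs of fixed radius centered at $2+in$, for $n\in\Z$. For $0\leq\Re(s)\leq2$ and $|\Im(s)-n|\leq1$, this gives
$$\frac{L'}{L}(s,\tau)=\sum_z\frac1{s-z}+O(B_n),\qquad B_n=d_\tau^{1+\eps}(1+n^2),$$
with a sum over $O(B_n)$ zeros. The function $|s-z|^{-1}$ is locally integrable in the plane. So there is a line $\Re(s)=\sigma\in[\frac12+\frac\eps4,\frac12+\frac\eps2]$ on which $|L'/L|(1+|s|)^{-4}$ has integral $O(d_\tau^{1+\eps})$. Shifting the contour to this line proves (\ref{explicit}).

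\begin{lem}\label{equi}
There is $\kappa_0\in(0,1/3)$, which can be taken equal to $2\delta-5/3$ if $\delta>5/6$, with the following property. For $0<\kappa<\kappa_0$ there is $\eps'>0$ such that, for $q=p_1p_2$ with $p_1,p_2\asymp x^{\kappa/2}$,
$$\sum_{\tau\neq1}d_\tau|\Psi_\tau|=O(x^{2\delta-\eps'}).$$
\end{lem}
\noindent{\it Proof}. Bourgain, Gamburd and Sarnak \cite[Theorem 1.1]{BGS} proved that the gap above the lowest eigenvalue of $\Lambda(q)\backslash\H$ is bounded below, uniformly in square-free $q$. So there is $\theta\in(1/2,\delta)$ with $\mathcal Z_\tau\subset(1/2,\theta]$ for all $q$ and all $\tau\neq1$. Since $\sum d_\tau^2\leq q^3$, formula (\ref{explicit}) bounds our sum by $O(q^3x^{2\theta+\eps})$. Thus $\kappa_0=2(\delta-\theta)/3$ is admissible.

For $\delta>5/6$ we use the counting argument of Sarnak and Xue \cite{SX} and Gamburd \cite{Ga}. Take for the moment $x=q^3$. In $\sum_\tau d_\tau\Psi_\tau$, only geodesics congruent to $I$ survive, each with weight $O(q^3T)$. By (S2), each is represented by a hyperbolic matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\equiv I\bmod q$ with entries $O(x)$. Such a matrix has $a\equiv1\bmod q$, $a+d\equiv2\bmod q^2$ and $bc=ad-1\neq0$. By the divisor bound there are $O(x^{2+\eps}q^{-3})$ of them. Since $\widetilde\varphi>0$ on the real line, (\ref{explicit}) yields
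\begin{equation}\label{density}
\sum_\tau d_\tau\sum_{s\in\mathcal Z_\tau}q^{6s}=O(q^{6+\eps})\qquad\text{for every }\eps>0.
\end{equation}
Each $\tau\neq1$ factors through ${\bf G}_{q'}$ for some $q'\in\{p_1,p_2,p_1p_2\}$ with $d_\tau\geq q'/9$. Applying (\ref{density}) to $q'$ shows that $\mathcal Z_\tau\subset(1/2,5/6+\eps]$ when the primes are large.

Return to $q\asymp x^\kappa$, so that $x\geq q^3$. For these zeros, $x^{2s}\leq(x/q^3)^{5/3+2\eps}q^{6s}$. By (\ref{explicit}) and (\ref{density}), the sum in the lemma is $O(x^{\eps}(qx^{5/3}+q^3x))$ for every $\eps>0$. Both terms are admissible when $\kappa<2\delta-5/3$. $\square$

\subsection{The bias of traces}
Let $\Kl(a,b;q)$ be the Kloosterman sum, and expand
$$\cos(2\pi\tr(g)/q)=\sum_\tau c_\tau(q)\chi_\tau(g)\qquad(g\in{\bf G}_q).$$
The use of products of two primes to find large Kloosterman sums is due to Michel \cite{Mi}.

\begin{lem}\label{bias}
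We have $|c_\tau(q)|\leq Cd_\tau q^{-3/2}$. For large $P$, there is a set $\mathcal Q$ of at least $cP^2/\log^2P$ moduli $q=p_1p_2$, with $P\leq p_1<p_2\leq2P$, for which $|c_1(q)|\geq q^{-3/2}(\log P)^{-4}$.
\end{lem}
\noindent{\it Proof}. By the Chinese remainder theorem, it suffices for the upper bound to expand $e(a\tr(g)/p)$ on ${\bf G}_p$, with $p\nmid a$. Given the diagonal entries $y,y'$ of $g$, there are $p-1$ choices for the other two entries, and $p$ more if $yy'=1$. Hence
$$\sum_{g\in{\bf G}_p}e(a\tr(g)/p)=p\Kl(a,a;p)=O(p^{3/2}).$$
Let $\tau\neq1$. We read the following from the character table of ${\bf G}_p$. On the regular elements of each of the two maximal tori, $\chi_\tau$ is a signed sum of at most two characters of the torus, and the conjugacy classes have a common size $O(p^2)$. It is $O(\sqrt p)$ on the $O(p^2)$ non-central elements of trace $\pm2$, and $O(p)$ on the center. Weil's bound gives $\sum_z\alpha(z)e(a(z+z^{-1})/p)=O(\sqrt p)$ for any character $\alpha$ of either torus. So $\sum_ge(a\tr(g)/p)\overline{\chi_\tau(g)}=O(p^{5/2})$. Dividing by $\#{\bf G}_p$ and using $d_\tau\geq(p-1)/2$ proves the first claim.

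The same computation gives
$$c_1(q)=\frac{q}{\#{\bf G}_q}\Kl(\bar p_2,\bar p_2;p_1)\Kl(\bar p_1,\bar p_1;p_2),$$
where the bars denote inverses modulo the other prime. The numbers $\Kl(a,1;p)/\sqrt p$, for $a\neq0$, follow the Sato--Tate law with discrepancy $O(p^{-1/4})$ \cite{Ka,Ni}. Since $\Kl(a,a;p)=\Kl(a^2,1;p)$, for $p\in[P,2P]$ only $O(P/\log^2P)$ classes $a$ satisfy $|\Kl(a,a;p)|\leq\sqrt p\,(\log P)^{-2}$. Each class contains at most two primes of $[P,2P]$. So only $O(P^2/\log^3P)$ pairs $(p_1,p_2)$ have to be discarded. $\square$

\subsection{Proof of Theorem \ref{arith}}
Fix $0<\kappa<\kappa_0$ and $\rho>G(X)$. Let $x$ be large, and put $Q=P^2=x^\kappa$. For $q\in\mathcal Q$ define
$$\phi_q(u)=\varphi(u-T)\cos\left(\frac{4\pi\cosh(u/2)}q\right).$$
A closed geodesic of length $\ell$ has $|\tr|=2\cosh(\ell/2)$, so $\mathcal S_X(\phi_q)=\sum_\tau c_\tau(q)\Psi_\tau$. By (\ref{explicit}) we have $\Psi_1\asymp x^{2\delta}$. Lemmas \ref{equi} and \ref{bias} then give
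$$|\mathcal S_X(\phi_q)|\geq cQ^{-3/2}x^{2\delta}(\log P)^{-4}.$$
Let $\phi=\sum_{q\in\mathcal Q}\pm\phi_q$, with the signs chosen so that $\mathcal S_X(\phi)=\sum_q|\mathcal S_X(\phi_q)|$. We apply Proposition \ref{trace} to $\phi$.

On the support of $\phi$, the phases $4\pi\cosh(u/2)/q$ have derivative $\asymp x/Q$. Integration by parts shows that the terms $\widetilde\phi(\lambda)$, $\lambda\in\mathcal F$, contribute $O(1)$. The same is true of the part $|y|\geq Cx/Q$ of the integral, for $C$ large. The difference of two distinct phases has derivative at least $cx/Q^2\geq cx^{1/3}$, so $\|\phi\|_{L^2}^2=O(\#\mathcal Q)$. Using the Cauchy--Schwarz inequality and Plancherel's formula on the range $|y|\leq Cx/Q$, we obtain
$$\#\mathcal Q\cdot Q^{-3/2}x^{2\delta}(\log P)^{-4}=O\left((x/Q)^{\delta+1/2}x^{2\rho}(\#\mathcal Q)^{1/2}+1\right).$$
Since $\#\mathcal Q=Q^{1-o(1)}$, letting $x\to\infty$ gives
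$$2\delta-\kappa\leq(1-\kappa)(\delta+1/2)+2\rho,$$
that is, $\rho\geq(1+\kappa)(\delta/2-1/4)$. It remains to let $\kappa\to\kappa_0$ and $\rho\to G(X)$. $\square$

\end{document}
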